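\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hr}{\mathscr{H}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hx}{\hat\xi}
\newcommand{\Sob}{\mathrm{H}^2}

\begin{document}
\title[$N$-body systems with $o(1/|x|)$ interactions]
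{$N$-body systems with $o(1/|x|)$ interactions and generic kinetic energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
An $N$-body Schr\"odinger operator with $o(1/|x|)$ interactions satisfies the Mourre
estimate, but it lacks the regularity needed for the limiting absorption principle. We fix
arbitrary interactions of this size, with the usual long-range tails allowed. For almost
every kinetic energy, we prove that there is no singular continuous spectrum and that the
asymptotic velocity exists. For three particles, this means for almost all masses.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Mourre devised his commutator method \cite{m} to exclude singular continuous spectrum for
three-body Schr\"odinger operators. Perry, Sigal and Simon \cite{pss} carried it over to any
number of particles. The method has two inputs. The first is the Mourre estimate, a
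positivity property of a commutator. The second is some control of a double commutator,
which turns this positivity into the limiting absorption principle (LAP). The second input
was weakened to the class $\Cc^{1,1}$ (cf. \cite{abg}), localized in energy in \cite{s}, and
exploited in a new way by Gol\'enia and Jecko \cite{gj}. As far as the LAP is concerned, it
cannot be dropped (cf. \cite[Appendix 7.B]{abg}). If nothing is known about a potential
except its size, this input amounts to a short-range condition, whereas the Mourre estimate
only requires the decay $o(1/|x|)$. The nature of the continuous spectrum between these two
conditions is a long-standing question (cf. \cite{gm}). We answer it for $N$-body systems
with almost every kinetic energy.

Let us describe the operators. Let $(X_a)_{a\in\Ac}$ be a finite family of subspaces of
$X=\R^n$ that is stable under intersection and contains $X$ and $X_0:=\{0\}$. Let $\pi_a$
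be the orthogonal projection onto $X_a$. We write $x_a=\pi_ax$ and
$x^a=x-x_a\in X^a:=X_a^\perp$. For $X_a\neq X$, let $V_a=U_a+W_a$, where $U_a$ and $W_a$
are real functions on $X^a$. We always assume that, for some $\mu>0$,
\begin{equation}\label{eq:V}
\begin{gathered}
U_a(1-\Delta)^{-1}\text{ is compact on }L^2(X^a),\\
\eps(V):=\max_a\lim_{R\to\infty}\big\|\,|x|U_a\big\|_{L^\infty(|x|>R)}<\infty,\\
W_a\in\Cc^1,\qquad \lim_{|x|\to\infty}W_a(x)=0,\qquad
|\nabla W_a(x)|\leq C\langle x\rangle^{-1-\mu}.
\end{gathered}
\end{equation}
No derivative, symmetry or oscillation of $U_a$ is assumed. Let $\Mc$ be a vector space of
real symmetric $n\times n$ matrices that contains every $\pi_a$. We equip it with Lebesgue
measure and denote by $\Mc_+$ its open cone of positive definite elements. With
$p=-i\nabla$, set
\[
H_G=\tfrac12\,p\cdot Gp+V(x),\qquad V(x)=\sum_aV_a(x^a),\qquad G\in\Mc_+ .
\]
This operator is self-adjoint on the Sobolev space $\Sob(X)$.

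\begin{theorem}\label{th:1}
Assume \eqref{eq:V} with $\eps(V)=0$. For almost every $G\in\Mc_+$:
\begin{enumerate}
\item $H_G$ has no singular continuous spectrum.
\item There is a vector $P^+$ of commuting self-adjoint operators such that, for every
continuous function $J$ vanishing at infinity,
\[
e^{itH_G}J(x/t)e^{-itH_G}\longrightarrow J(P^+)\quad\text{strongly as }t\to+\infty .
\]
Moreover, $\ind_{\{0\}}(P^+)$ is the projection onto the pure point subspace of $H_G$.
\end{enumerate}
\end{theorem}

Consider $N$ particles in $\R^\nu$ with the center of mass removed, and let the $X_a$ be the
collision subspaces. We can take for $\Mc$ the space of quadratic forms
$\sum_{i,j}k_{ij}\,p_i\cdot p_j$, restricted to $\sum_ip_i=0$. The forms $p_i\cdot p_j$ with
$i<j$ are a basis of $\Mc$. For $N=3$, so are the three forms $|p_i|^2$. This gives

\begin{corollary}\label{co:particles}
Fix interactions as in Theorem~\ref{th:1} between $N$ particles, in any dimension. If
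$N=3$, both conclusions hold for the kinetic energy $\sum_i|p_i|^2/2m_i$, for almost all
masses. For any $N$ and any masses, they hold for the kinetic energy
\[
\sum_i|p_i|^2/2m_i+\sum_{i<j}k_{ij}\,p_i\cdot p_j
\]
for almost all $(k_{ij})$ that keep it positive definite.
\end{corollary}

For interactions of size $O(1/|x|)$, such as Wigner--von Neumann potentials, the Mourre
estimate itself can fail at some energies. Our method still applies at high energy, with
no smallness assumption.

\begin{theorem}\label{th:2}
Assume \eqref{eq:V} and that every $|x|U_a$ is bounded. For each compact
$\Oc'\subset\Mc_+$ there is $E_0$ such that, for almost every $G\in\Oc'$, the spectrum of
$H_G$ in $[E_0,\infty)$ is purely absolutely continuous.
\end{theorem}

\begin{rem}\label{r:limit}
The exceptional null sets depend on $V$, and we do not know whether they are empty. For
$N\geq4$, the kinetic energies with all $k_{ij}=0$ form a null set of $\Mc$. Our results
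therefore say nothing about them.
\end{rem}

Let us compare with earlier work. Under a short-range condition on the $U_a$, both parts of
Theorem~\ref{th:1} are known for every $G$. For the first part, see \cite{pss,abg}. The
second goes back to Graf \cite{g} and Derezi\'nski \cite{d}; see also \cite{dg}. For $N\geq3$
we know of no result of either kind under a bare size condition beyond the short-range
class. With one commutator, Gol\'enia and Mandich \cite{gm} obtained the Rajchman property
of spectral measures, which does not exclude a singular part. On the half-line, Kiselev
\cite{k} proved that $O(1/x)$ potentials produce no singular continuous spectrum and that
this rate is optimal. For one particle in higher dimension, the results that we know require
oscillation or angular regularity (e.g. \cite{gj2,de1,pe,sa}). A square integrability
condition alone does not preserve the absolutely continuous spectrum there \cite{by}.

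We do not prove a LAP. We use $G$ as an additional position variable. Its conjugate momenta
provide observables that increase in time and commute with \emph{all} the potentials. We then
insert their square roots into the convex function of Graf \cite{g}. This yields propagation
estimates in which the $U_a$ between distant clusters are never differentiated. The idea of
averaging over a parameter to treat rough potentials appears, for one particle, in the
works of Denisov \cite{de2} and Safronov \cite{sa}. The geometric construction and the
velocity bounds that we adapt are presented in \cite{dg}.

The paper is arranged as follows. Section~\ref{tools} states a local result,
Theorem~\ref{th:main}, derives Theorems~\ref{th:1}(1) and~\ref{th:2} from it, and explains the
method. Theorem~\ref{th:main} is proved in Section~\ref{proof}, and Theorem~\ref{th:1}(2) in
Section~\ref{velocity}. Appendices~\ref{calculus} and~\ref{apriori} contain the symbolic
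calculus and the a priori bounds.

\section{The kinetic energy as a variable.}\label{tools}

\subsection{Basic facts and notation}

Scalar products are linear on the right. We write $b\preceq a$ if $X_b\supset X_a$. In this
case $V_b$ depends on $x^a$ only. For $d\geq0$, let
\[
Y_a(d)=\{y\in X:\ |y^b|>d\text{ for all }b\not\preceq a\}.
\]
Let $A=(x\cdot p+p\cdot x)/2$. On $X^a$ we have
$x\cdot\nabla U_a=\mathrm{div}(xU_a)-(\dim X^a)U_a$. Hence \eqref{eq:V} implies that
\[
[H_G,iA]=p\cdot Gp-x\cdot\nabla V
\]
is a bounded form on $\Sob(X)$. We denote spectral projections by $E_\Ic(\cdot)$. We shall
use the $N$-body Mourre estimate, which only requires that $V_a(1-\Delta)^{-1}$ and
$(1-\Delta)^{-1}(x\cdot\nabla V_a)(1-\Delta)^{-1}$ be compact on $L^2(X^a)$
(cf. \cite{pss,fh} and \cite[Section 6.4]{dg}). In our setting it reads as follows.

\begin{proposition}\label{p:mourre}
Let $\eps(V)=0$ and $G\in\Mc_+$. Outside a closed countable set, every real number lies in
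an open interval $\Ic$ such that $E_\Ic(H_G)[H_G,iA]E_\Ic(H_G)\geq cE_\Ic(H_G)$ for some
$c>0$.
\end{proposition}

\subsection{A local version of the main result}\label{local}

Let $\Oc$ be open and relatively compact in $\Mc_+$, and let $\Ic$ be a bounded open
interval. Let $\Oc'\subset\Oc$ and $\Ic'\subset\Ic$ be compact, and let $c_0,C_0>0$. We call
these objects, together with $\Mc$ and the $X_a$, the \emph{data}. Our local assumption is
that, for all $G\in\Oc$,
\begin{equation}\label{eq:M}
\begin{gathered}
\|p^2(H_G+i)^{-1}\|\leq C_0,\\
E_\Ic(H_G)[H_G,iA]E_\Ic(H_G)\geq c_0E_\Ic(H_G).
\end{gathered}
\end{equation}

\begin{theorem}\label{th:main}
There is $\eps_0>0$, depending only on the data, with the following property. If
\eqref{eq:V} and \eqref{eq:M} hold and $\eps(V)<\eps_0$, then for almost every $G\in\Oc'$ the
spectrum of $H_G$ in $\Ic'$ is purely absolutely continuous.
\end{theorem}

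The proof is in Subsection~\ref{s:proof-main}.

\begin{proof}[Proof of Theorem~\ref{th:1}(1)]
Let $G_0\in\Mc_+$ and let $E$ lie outside the countable set of Proposition~\ref{p:mourre}.
Since the commutator is a bounded form on $\Sob$, there are $c,C>0$ such that
\[
\langle u,[H_G,iA]u\rangle\geq c\|u\|^2-C\|(H_G-E)u\|^2,\qquad u\in\Sob,
\]
for $G=G_0$. With other constants, this persists for $G$ near $G_0$, because both $H_G$ and
$[H_G,iA]$ change by $O(|G-G_0|)$ as maps from $\Sob$ to $L^2$. So \eqref{eq:M} holds for
some data such that $\Oc'\times\Ic'$ is a neighborhood of $(G_0,E)$. Countably many such
products, which we call \emph{charts}, cover all these pairs $(G_0,E)$. By
Theorem~\ref{th:main}, for almost every $G$ the singular part of $H_G$ is carried by a
countable set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
By dilation, $k^{-2}H_G$ is unitarily equivalent to the operator with potential
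$V^{(k)}(x)=k^{-2}V(x/k)$. Let $k\to\infty$. Then $\|\,|x|U_a^{(k)}\|_\infty=O(1/k)$, and
$V^{(k)}\to0$ in the norm of maps from $\Sob$ to $L^2$. Therefore $\eps(V^{(k)})\to0$, and
$x\cdot\nabla V^{(k)}\to0$ in the norm of forms on $\Sob$. Now
$[H_G,iA]=2H_G-2V-x\cdot\nabla V$. So for large $k$ the potential $V^{(k)}$ satisfies
\eqref{eq:M} with $\Ic=(1,4)$, $c_0=1$, and fixed $\Oc\supset\Oc'$ and $C_0$. Apply
Theorem~\ref{th:main} with $\Ic'=[2,3]$ and $k^2=(3/2)^m$, for all large integers $m$.
\end{proof}

\subsection{Test vectors and propagation estimates}\label{s:test}

We work in $\Hr=L^2(\Mc\times X)$. On functions supported in $\Oc\times X$, let $H$ act as
$H_G$ in each fiber, and write $\phi_t=e^{-itH}\phi$. We fix cutoffs with values in $[0,1]$
that depend only on the data:
\[
\zeta,\zeta_1\in\Cc_c^\infty(\Oc),\qquad \varphi,\tau,\tau_1\in\Cc_c^\infty(\Ic).
\]
We require that $\zeta=1$ on $\Oc'$, that $\varphi=1$ on $\Ic'$, and that in both lists each
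function equals $1$ near the support of the preceding one.

\begin{definition}\label{d:test}
A \emph{test vector} is $\psi(G)=\zeta(G)\varphi(H_G)f$, with $f\in\Cc_c^\infty(X;\R)$. Let
$s\geq1$, and let $J=1$ or $J\in\Cc_c^\infty(X;\R)$. The corresponding \emph{restarted
vector} is
\[
\psi^s=\tau(H)e^{isH}J(x/s)e^{-isH}\psi .
\]
\end{definition}

For $J=1$ we have $\psi^s=\psi$. Other choices of $J$ are needed only in
Section~\ref{velocity}. Set
\[
\gamma=p-G^{-1}x/t,\qquad \gamma_a=\pi_a\gamma .
\]
The components of $\gamma$ commute. The core of the paper is

\begin{proposition}\label{p:prop}
Let $d>0$. There are $d',L,\eps_1>0$, depending only on $d$ and the data, such that the
following holds under \eqref{eq:V}, \eqref{eq:M} and $\eps(V)<\eps_1$. For every test vector
$\psi$, every $a$, and every $j\in\Cc_c^\infty(Y_a(d))$,
\begin{gather}
\int_1^\infty\big(\|\ind_{|x|\leq d't}\,\psi_t\|^2+\|\ind_{|x|\geq Lt}\,\psi_t\|^2\big)
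\frac{dt}t<\infty,\label{eq:minvel}\\
\int_1^\infty\big\||\gamma_a|^{1/2}j(x/t)\psi_t\big\|^2\,\frac{dt}t<\infty .\label{eq:graf}
\end{gather}
Moreover, there is a sequence $s_k\to\infty$, independent of $a$, $j$ and $J$, such that
\begin{equation}\label{eq:restart}
\sup_k\int_{s_k}^\infty\big\||\gamma_a|^{1/2}j(x/t)\psi^{s_k}_t\big\|^2\,\frac{dt}t<\infty .
\end{equation}
\end{proposition}

The norms are those of $\Hr$. By Fubini's theorem, \eqref{eq:minvel} and \eqref{eq:graf}
hold in almost every fiber.

\subsection{A criterion for absolute continuity}

The next statement takes the place of the LAP. Its proof is an application of the classical
Hardy--Stein identity for harmonic functions.

\begin{proposition}\label{p:ac}
Let $B$ be a self-adjoint operator, $\Pi$ a bounded self-adjoint operator, and $f$ a vector.
Set
\[
m(t)=\|(1-\Pi)e^{-itB}f\|^2+\|\Pi e^{itB}f\|^2 .
\]
If $\int_1^\infty m(t)\,dt/t<\infty$, then the spectral measure of $f$ is absolutely
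continuous.
\end{proposition}

\begin{proof}
For $z=E+i\eta$ with $\eta>0$, let $u_\pm=(B-E\mp i\eta)^{-1}f$ and
$F(z)=\langle f,u_+\rangle$. Then $\rho:=\mathrm{Im}\,F=\eta\|u_\pm\|^2$ and
\[
F'(z)=\langle u_-,u_+\rangle=\langle u_-,(1-\Pi)u_+\rangle+\langle\Pi u_-,u_+\rangle .
\]
Thus $\eta|F'|^2\leq2\rho\,(\|(1-\Pi)u_+\|^2+\|\Pi u_-\|^2)$. Plancherel's formula gives
\[
\int_0^1\!\!\int_\R\frac{\eta|F'|^2}{1+\rho}\,dE\,d\eta
\leq4\pi\int_0^1\!\!\int_0^\infty e^{-2\eta t}m(t)\,dt\,d\eta<\infty .
\]
Let $S(\eta)=\int_\R\big((1+\rho)\log(1+\rho)-\rho\big)dE$. For $\eta$ in a compact subset of
$(0,\infty)$, the function $\rho$ is bounded and integrable in $E$, and its derivatives are
$O(\rho)$. So we may differentiate under the integral. Since $\rho$ is harmonic and
$|\nabla\rho|=|F'|$, we find $S''(\eta)=\int|F'|^2(1+\rho)^{-1}dE$. By Taylor's formula at
$\eta=1$, the function $S$ is bounded on $(0,1]$. The Poisson integrals $\rho(\cdot,\eta)/\pi$
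of the spectral measure are therefore uniformly integrable, and the measure is absolutely
continuous.
\end{proof}

\subsection{Sketch of the proof and interpretation}

Let $y=x/t$, and suppose that $y$ stays near $X_a$ and away from the $X_b$ with
$b\not\preceq a$. The potentials $U_b$ between the clusters then have size $\eps/t$. In
Graf's argument they produce an error $\eps|\gamma_a|/t$, while the positive term is
$|\gamma_a|^2/t$. The error dominates when $\gamma_a$ is small, and this is where the state
concentrates.

Let $\partial_a$ be the derivative in $G$ in the direction $\pi_a$. The observable
\[
i\partial_a-|\pi_aG^{-1}x|^2/2t
\]
commutes with $V$, and its Heisenberg derivative is exactly $|\gamma_a|^2/2$. Divided by
$t$, it becomes an essentially nonnegative quantity $\ell_a$. It measures how far the past
motion of the clusters was from a uniform one. Because $V$ commutes with $\ell_a$, we may
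split the error as
\[
2\eps|\gamma_a|\leq\eps\big(\ell_a^{1/2}+\ell_a^{-1/2}|\gamma_a|^2\big).
\]
Graf's function is a smoothed maximum of quadratic functions of $y$, one for each $a$. We
subtract a small multiple of $\sqrt{\ell_a}$ from each of them. By concavity, this creates
precisely the two missing positive terms; see \eqref{eq:key}. It matters that the subtraction
is made \emph{inside} the maximum. The error and the new positive terms then carry the same
cutoff, and no rate for $|x|U_a\to0$ is needed.

The resulting estimates say that the state is outgoing in the future and incoming in the
past, up to errors in $L^2(dt/t)$. Proposition~\ref{p:ac} asks for nothing more.

\section{Proof of the absolute continuity.}\label{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{s:proof-main}

We assume Proposition~\ref{p:prop} for the moment. For a unit vector $e$, let $X_{a(e)}$ be
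the smallest $X_a$ that contains $e$. By compactness of the sphere, there are $c>0$, finitely
many unit vectors $e_k$, and real functions $j_k$ with the following properties. The $j_k$
are smooth and homogeneous of degree $0$ on $X\setminus\{0\}$, and $\sum_kj_k^2=1$. For
$y\in\supp j_k$ and $G\in\Oc$,
\[
|y^b|\geq c|y|\quad\text{if }b\not\preceq a(e_k),\qquad e_k\cdot G^{-1}y\geq c|y| .
\]
Set $\Pi=\sum_kj_k(x)\,\ind_{e_k\cdot p>0}\,j_k(x)$.

Let $d'$ and $L$ be given by Proposition~\ref{p:prop} for $d=1$. We apply this proposition a
second time with $d=cd'/3$, and we let $\eps_0$ be the smaller of the two values of $\eps_1$.
Choose $\vartheta\in\Cc_c^\infty((d'/2,\infty))$ equal to $1$ on $[d',L]$. Then
$\tilde j_k=\vartheta(|y|)j_k$ belongs to $\Cc_c^\infty(Y_{a(e_k)}(d))$, and
$e_k\cdot G^{-1}y\geq c':=cd'/2$ on its support.

Let $\theta\in\Cc_c^\infty((-c'/2,c'/2))$ equal $1$ near $0$. Let $\theta_1$ be smooth, equal
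to $1$ on $(-\infty,0]$ and to $0$ on $[c'/4,\infty)$. The three operators
$\theta_1(e_k\cdot p)$, $\theta(e_k\cdot\gamma)$ and $\tilde j_k(x/t)$ are semiclassical
operators in $y=x/t$, with parameter $1/t$. The product of their symbols vanishes, so their
product is $O(1/t)$. Since $|1-\theta(z)|\leq C|z|^{1/2}$, a test vector satisfies
\[
\|\ind_{e_k\cdot p\leq0}\,\tilde j_k(x/t)\psi_t\|
\leq C\big\||\gamma_{a(e_k)}|^{1/2}\tilde j_k(x/t)\psi_t\big\|+O(1/t).
\]
With \eqref{eq:minvel} and \eqref{eq:graf}, we obtain
$\int_1^\infty\|(1-\Pi)\psi_t\|^2dt/t<\infty$. Complex conjugation exchanges $\psi_t$ with
$\psi_{-t}$, and $\Pi$ with $1-\Pi$. So the same holds for $\|\Pi\psi_{-t}\|^2$.

By Fubini's theorem and Proposition~\ref{p:ac}, the vector $\varphi(H_G)f$ is absolutely
continuous for almost every $G\in\Oc'$. It remains to let $f$ run through a countable total
set. \qed

\medskip
The rest of this section proves Proposition~\ref{p:prop}.

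\subsection{The moving frame}\label{s:frame}

Let $\delta=\min(\mu,1/(100n))$. We consider a restarted vector $\psi^s$ and times $t\geq s$.
All $O(\cdot)$ terms are uniform in $s$; they may depend on $V$, $f$ and $J$. We perform the
unitary pseudo-conformal transformation
\begin{equation}\label{eq:lens}
w_t(G,y)=t^{n/2}e^{-it\,y\cdot G^{-1}y/2}\,\psi_t^s(G,ty).
\end{equation}
It turns $x/t$ into $y$ and $\gamma$ into $\hx:=-it^{-1}\nabla_y$. The equation becomes
\begin{equation}\label{eq:w}
i\partial_tw_t=\big(K+V(ty)\big)w_t,\qquad K=\tfrac12\,\hx\cdot G\hx .
\end{equation}
Let $\|u\|_2=\sum_{|\alpha|\leq2}\|\hx^\alpha u\|$.

Let $\Op$ be the Weyl quantization with parameter $1/t$. The variable dual to $y$ is $\xi$.
The variable dual to $G$, for the trace pairing, is $\Lambda\in\Mc$. Set
\[
\lambda_a=-\mathrm{tr}(\Lambda\pi_a),\qquad \ell_a=\lambda_a+t^{-\delta},
\]
so that $\Op(\lambda_a)=it^{-1}\partial_a$. On symbols, $t(\partial_t+i[K,\cdot])$ acts to
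leading order as the vector field $\Lc$ given in \eqref{eq:A3}. It satisfies
\begin{equation}\label{eq:L}
\begin{gathered}
\Lc t=t,\qquad\Lc G=0,\qquad \Lc y=G\xi,\\
\Lc\xi=-\xi,\qquad\Lc\lambda_a=\tfrac12|\xi_a|^2-\lambda_a .
\end{gathered}
\end{equation}

Let $T$ be the wave packet transform in the variable $G$ alone (see
Appendix~\ref{calculus}). It is an isometry that commutes with $\hx$ and with functions of
$y$. We put $v=Tw_t$, which is a function of $(y,G,\Lambda)$. Unspecified integrals are taken
over these three variables. Let
\[
\Gamma_t=\big\{G\in\supp\zeta_1,\ |y|\leq L,\
-t^{-\delta}/4\leq\lambda_a\leq L\text{ for all }a\big\}.
\]
The following lemma is proved in Appendix~\ref{apriori}.

\begin{lemma}\label{l:apriori}
There is $L$, depending only on the data, such that
\[
\|w_t\|_2=O(1),\qquad
\sum_{|\alpha|\leq2}\int_{\Gamma_t^c}|\hx^\alpha v|^2=O(t^{-1/2}).
\]
If $w^1$ denotes the function $w$ for $J=1$, then $\|w_s-J(y)w_s^1\|_2=O(1/s)$.
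\end{lemma}

Let $\chi(t;y,G,\Lambda)\in[0,1]$ be a product of fixed smooth cutoffs in $G$, $y$,
$\lambda_a$ and $t^\delta\lambda_a$. We take it equal to $1$ on $\Gamma_t$ and supported where
$G\in\Oc$, $|y|\leq2L$ and $-t^{-\delta}/2\leq\lambda_a\leq2L$. On its support,
\begin{equation}\label{eq:ell}
t^{-\delta}/2\leq\ell_a\leq2L+1 .
\end{equation}

\subsection{A modified Graf function}\label{s:graf}

Let $|y|_G^2=y\cdot G^{-1}y$. The projection onto $X_a$ that is orthogonal for this norm is
$P_a=G_aG^{-1}$. Here $G_a$ is the inverse of $\pi_aG^{-1}\pi_a$ on $X_a$, extended by $0$ on
$X^a$. Let $d_a=|y-P_ay|_G$ and $f_a=|P_ay|_G^2/2$.

For a small $r>0$, set
\[
\rho_a=r^{1+\dim X_a},\qquad\rho_*=r^{1+n},\qquad \kappa=\tfrac12\rho_*(2L+1)^{-1/2}.
\]
Let $M$ be the convolution of $z\mapsto\max_az_a$ on $\R^\Ac$ with a smooth probability
density supported in $\{\max_a|z_a|\leq\rho_*/4\}$. We write $M_a$ and $M_{ab}$ for its
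partial derivatives. The function $M$ is convex, $M_a\geq0$, and $\sum_aM_a=1$. On the support
of $M_a$ we have $z_a\geq z_b-\rho_*/2$ for all $b$. On $\supp\chi$, define
\begin{gather*}
F_0=\tfrac14|y|_G^2+\rho_0,\qquad F_a=f_a+\rho_a-\kappa\sqrt{\ell_a}\quad(a\neq0),\\
R=M(F),\qquad q_a=M_a(F).
\end{gather*}
The choice of $F_0$ will bring in the Mourre estimate. The terms $\kappa\sqrt{\ell_a}$ are
too small to affect Graf's geometry:

\begin{lemma}\label{l:geom}
There is $C_1$, depending only on the data, such that the following holds for $r$ small
enough. For some $d'>0$, which depends only on $r$ and the data, we have on
$\supp(\chi q_a)$
\[
|y^a|\leq C_1\sqrt r,\qquad y\in Y_a(d').
\]
In particular, $\chi q_0=\chi$ for $|y|\leq d'$.
\end{lemma}

\begin{proof}
Let $\omega_0=1/4$ and $\omega_a=1/2$ for $a\neq0$. We have $f_a=(|y|_G^2-d_a^2)/2$ and
$0\leq\kappa\sqrt{\ell_a}\leq\rho_*/2$. So on $\supp(\chi q_a)$,
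\[
\omega_ad_a^2-\rho_a\leq\omega_cd_c^2-\rho_c+\rho_*\quad\text{for all }c .
\]
Taking $X_c=X$ gives $d_a^2\leq4\rho_a\leq4r$. If $b\not\preceq a$, take
$X_c=X_a\cap X_b\neq X_a$. Then $\rho_c\geq\rho_a/r$, and so
$d_c^2\geq2(r^{-1}-2)\rho_a$. On the other hand, $d_c^2\leq C(d_a^2+d_b^2)$ uniformly for
$G\in\Oc$. Hence $d_b^2\geq\rho_*$ if $r$ is small.
\end{proof}

Let $a\neq0$ and $k_a=\frac12|\xi_a|^2+(1-\delta)t^{-\delta}$. By \eqref{eq:L},
\[
\Lc\ell_a=k_a-\ell_a,\qquad \Lc k_a=-|\xi_a|^2-\delta(1-\delta)t^{-\delta}.
\]
It follows that
\begin{equation}\label{eq:LF}
\Lc F_a=P_ay\cdot\xi_a-\tfrac\kappa2\,\ell_a^{-1/2}(k_a-\ell_a)
\end{equation}
and
\begin{equation}\label{eq:key}
\begin{split}
(\Lc^2+\Lc)F_a
&=\xi\cdot G_a\xi+\tfrac\kappa4\,\ell_a^{-3/2}(k_a-\ell_a)^2
-\tfrac\kappa2\,\ell_a^{-1/2}\Lc k_a\\
&=\xi\cdot G_a\xi+\tfrac\kappa4\big(\ell_a^{1/2}+\ell_a^{-1/2}|\xi_a|^2
+\ell_a^{-3/2}k_a^2\big)\\
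&\qquad-\tfrac\kappa2(1-\delta)^2\,t^{-\delta}\ell_a^{-1/2}.
\end{split}
\end{equation}
The last term is $O(t^{-\delta/2})$ by \eqref{eq:ell}. Note that \eqref{eq:LF} depends on
$\xi$ only through $\xi_a$. For $a=0$ we have $\Lc F_0=y\cdot\xi/2$ and
$(\Lc^2+\Lc)F_0=\xi\cdot G\xi/2$.

\subsection{The positive commutator}

We define
\begin{gather*}
\Phi(t)=\big\langle w_t,\Op\big(\chi(R+\Lc R)\big)w_t\big\rangle,\qquad
\Ec(t)=\sum_a\int\chi q_a\,e_a,\\
e_0=|v|^2,\qquad
e_a=\ell_a^{1/2}|v|^2+\ell_a^{-1/2}|\hx_av|^2+\ell_a^{-3/2}\big||\hx_a|^2v\big|^2
\quad(a\neq0).
\end{gather*}

\begin{proposition}\label{p:comm}
Let $r$ be small enough, depending on the data. There is $\eps_1>0$, depending only on $r$
and the data, with the following property. If $\eps(V)<\eps_1$, there are $c>0$ and $t_0$
such that, for $t\geq s\geq t_0$,
\begin{gather}
-O(1)\big(1+\Ec(t)\big)\leq\Phi(t)\leq O(1),\label{eq:Phi}\\
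t\,\Phi'(t)\geq c\,\Ec(t)-O(t^{-\delta/2}).\label{eq:dPhi}
\end{gather}
\end{proposition}

\begin{proof}
We have $\Lc R=\sum_aq_a\Lc F_a$. By \eqref{eq:ell} and \eqref{eq:LF}, the symbol
$\chi(R+\Lc R)$ is the sum of
\[
-\tfrac\kappa4\sum_{a\neq0}\chi q_a\ell_a^{-1/2}|\xi_a|^2
\]
and of an affine function of $\xi$ with bounded coefficients. So \eqref{eq:Phi} follows from
\eqref{eq:A2} and Lemma~\ref{l:apriori}.

We now differentiate $\Phi$, using \eqref{eq:w} and \eqref{eq:A3}. The operator $\Op(\chi R)$
commutes with $V(ty)$. We have
\[
(\Lc^2+\Lc)R=\sum_{a,b}M_{ab}(F)\,\Lc F_a\,\Lc F_b+\sum_aq_a(\Lc^2+\Lc)F_a .
\]
By \eqref{eq:A2} and the convexity of $M$, the first sum contributes at least
$-O(t^{-1/2})$. The coefficients of $(\Lc\chi)(R+\Lc R)$ are $O(t^{2\delta})$ and vanish on
$\Gamma_t$. By Lemma~\ref{l:apriori}, this symbol contributes $O(t^{2\delta-1/2})$. Therefore
\[
t\,\Phi'(t)\geq\sum_aQ_a-O(t^{-1/4}),
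\]
where, with $B_a=\Op(\chi q_a\Lc F_a)$ and in the sense of forms,
\[
Q_a=\big\langle w_t,\big(\Op(\chi q_a(\Lc^2+\Lc)F_a)+it[V(ty),B_a]\big)w_t\big\rangle .
\]
Lemmas~\ref{l:outer} and~\ref{l:inner} below now give \eqref{eq:dPhi}.
\end{proof}

\begin{lemma}\label{l:outer}
There is $\eps_1>0$, depending only on $r$ and the data, such that for $\eps(V)<\eps_1$,
$a\neq0$ and large $t$,
\[
Q_a\geq\frac\kappa{32}\int\chi q_ae_a-O(t^{-\delta/2}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:key} and \eqref{eq:A2}, the first term of $Q_a$ is at least
\[
\frac\kappa{16}\int\chi q_ae_a-O(t^{-\delta/2}).
\]

The operator $B_a$ is a differential operator in $y_a$ alone, with coefficients that are
operators in $G$ depending on $y$. It therefore commutes, as a form, with $V_b(ty^b)$ for
$b\preceq a$. For the remaining indices $b$, Lemma~\ref{l:geom} shows that the coefficients of
$B_a$ vanish unless $|y^b|>d'$.

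We can write $B_a$ as a sum of terms $\hx^\alpha\Op(c)\hx^\beta$ with
$|\alpha|,|\beta|\leq1$ and $\|\Op(c)\|=O(t^{\delta/2})$. Since
$[\hx,W_b(ty^b)]=-i(\nabla W_b)(ty^b)$, the $W_b$ with $b\not\preceq a$ contribute
$O(t^{-\mu+\delta/2})=O(t^{-\delta/2})$.

It remains to treat $U(y)=t\,\ind_{Y_a(d')}(y)\sum_{b\not\preceq a}U_b(ty^b)$. For large $t$
we have $|U|\leq|\Ac|\eps_1/d'$. We leave this commutator unexpanded. Write
$\Lc F_a=\sum_\alpha c_\alpha\xi^\alpha$. As $U$ commutes with $T$, \eqref{eq:A1} gives
\[
2|\langle B_aw_t,Uw_t\rangle|
\leq2\|U\|_\infty\int\chi q_a\,|v|\,\Big|\sum_\alpha c_\alpha\hx^\alpha v\Big|+O(t^{-1/2}).
\]
By \eqref{eq:ell} and \eqref{eq:LF}, we have pointwise on $\supp\chi$
\[
|v|\,\Big|\sum_\alpha c_\alpha\hx^\alpha v\Big|
\leq C|v|\Big(|\hx_av|+\ell_a^{-1/2}\big||\hx_a|^2v\big|+\ell_a^{1/2}|v|\Big)\leq2Ce_a ,
\]
where $C$ depends only on the data. It suffices to choose $\eps_1$ with
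$4C|\Ac|\eps_1/d'\leq\kappa/32$.
\end{proof}

We shall need regularized square roots. Let
\[
\sigma_a=(\chi q_a+t^{-\delta})^{1/2}-t^{-\delta/2}.
\]
This bounded function has the same support as $\chi q_a$, and
\begin{equation}\label{eq:sigma}
\chi q_a=\sigma_a^2+2t^{-\delta/2}\sigma_a\geq\sigma_a^2 .
\end{equation}

\begin{lemma}\label{l:inner}
If $r$ is small enough, depending on the data, then
\[
Q_0\geq\frac{c_0}4\int\chi q_0|v|^2-O(t^{-\delta/2}).
\]
\end{lemma}

\begin{proof}
The operator $B_0$ is the symmetrized product of $\Op(\chi q_0)$ and $\Op(y\cdot\xi)/2$.
Hence
\[
it[V(ty),B_0]=-\tfrac12(x\cdot\nabla V)(ty)\,\Op(\chi q_0).
\]
The distribution $(x\cdot\nabla V)(ty)$ defines a form that is bounded for $\|\cdot\|_2$,
uniformly in $t$, and that commutes with $\Op(\sigma_0)$. Let
$S=\zeta_1\Op(\sigma_0)\zeta_1$, and let $u$ be the inverse image of $Sw_t$ under
\eqref{eq:lens}. By \eqref{eq:sigma} and \eqref{eq:A1},
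\begin{gather*}
\|u\|^2=\int\chi q_0|v|^2+O(t^{-\delta/2}),\\
2Q_0=\big\langle u,(\gamma\cdot G\gamma-x\cdot\nabla V)u\big\rangle+O(t^{-\delta/2}).
\end{gather*}
Moreover,
\[
\gamma\cdot G\gamma-x\cdot\nabla V=[H,iA]-2A/t+|x|_G^2/t^2\geq[H,iA]-2A/t .
\]

We regard $S$ as an operator in the original variables. By \eqref{eq:A4},
$[H,S](H+i)^{-1}=O(t^{-1/2})$. The Helffer--Sj\"ostrand formula then gives
$(H+i)[\tau_1(H),S]=O(t^{-1/2})$. Since $\tau_1(H)\psi_t^s=\psi_t^s$, we get
\[
\|(H+i)(u-\tau_1(H)u)\|=O(t^{-1/2}).
\]
So \eqref{eq:M} yields $\langle u,[H,iA]u\rangle\geq c_0\|u\|^2-O(t^{-1/2})$ and
$\|pu\|\leq C\|u\|+O(t^{-1/2})$, with $C$ depending only on the data. By Lemma~\ref{l:geom},
$|x|\leq C_1\sqrt r\,t$ on $\supp u$. Thus
\[
2|\langle u,Au\rangle|/t\leq2CC_1\sqrt r\,\|u\|^2+O(t^{-1/2}).
\]
We choose $r$ such that $2CC_1\sqrt r\leq c_0/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:prop}}

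Take $r$ as in Proposition~\ref{p:comm} and such that $C_1\sqrt r<d$. Integrating
\eqref{eq:dPhi} and using \eqref{eq:Phi}, we obtain
\begin{equation}\label{eq:int}
\int_s^\infty\Ec(t)\frac{dt}t\leq O(1)\big(1+\Ec(s)\big),\qquad s\geq t_0 .
\end{equation}
For $J=1$, this and Lemmas~\ref{l:apriori} and~\ref{l:geom} give \eqref{eq:minvel}. We also
get a sequence $s_k\to\infty$ along which $\Ec(s_k)\leq1$ for $J=1$. For general $J$ and
$s=s_k$, the last assertion of Lemma~\ref{l:apriori} gives
$\hx^\alpha w_s=J\hx^\alpha w^1_s+O(1/s)$ for $|\alpha|\leq2$. The weights in $\Ec(s)$ are
$O(s^{2\delta})$, so $\Ec(s_k)=O(1)$. In view of \eqref{eq:int}, both \eqref{eq:graf} and
\eqref{eq:restart} will follow from
\begin{equation}\label{eq:half}
\langle jv,|\hx_a|\,jv\rangle\leq O(1)\,\Ec(t)+O(t^{-\delta/2}).
\end{equation}

To prove \eqref{eq:half}, we may assume that $a\neq0$. By Lemma~\ref{l:geom} and the choice
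of $r$, we have $j\sigma_b=0$ unless $b\preceq a$. In that case $b\neq0$ and
$|\hx_a|\leq|\hx_b|$. For $\theta\in X$, the commutator of $|\hx_a|$ with $e^{i\theta\cdot y}$
has norm at most $|\theta|/t$. Writing $\sigma_b$ as a Fourier integral in $y$, we deduce
\[
\big\|[\,|\hx_a|,\sigma_b]\big\|=O(t^{-1+2\delta(n+3)})=O(t^{-1/2}).
\]
By \eqref{eq:sigma} and Lemma~\ref{l:apriori},
$v=\sum_b\sigma_b^2v+O(t^{-\delta/2})$. Therefore
\[
\langle jv,|\hx_a|\,jv\rangle
=\sum_{b\preceq a}\langle\sigma_bjv,|\hx_a|\,\sigma_bjv\rangle+O(t^{-\delta/2}).
\]
For fixed $(G,\Lambda)$, the quantity $\ell_b$ is a number. When it is positive, we have the
operator inequality $2|\hx_a|\leq\ell_b^{1/2}+\ell_b^{-1/2}|\hx_b|^2$ on $L^2(X)$. We insert
it and commute $\hx_b$ through $\sigma_bj$. Since $\sigma_b^2\leq\chi q_b$, this proves
\eqref{eq:half}. \qed

\section{The asymptotic velocity.}\label{velocity}

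\subsection{Motivation}

The usual proof of Theorem~\ref{th:1}(2) relies on propagation estimates that are uniform
over all states (cf. \cite{dg}). We have such estimates only for test vectors. They yield
weak limits, because the exponent $1/2$ in \eqref{eq:graf} controls expressions that are
linear in $\gamma$. The restarted vectors serve to show that these limits are strong.

\subsection{Proof of Theorem~\ref{th:1}(2)}

We use the countable family of charts from Subsection~\ref{local} and a countable total set
of functions $f$. For each $a$, we also fix a countable subset of $\Cc_c^\infty(Y_a(0))$ which
contains a function equal to $1$ near any given compact subset of $Y_a(0)$. Since
$\eps(V)=0$, Proposition~\ref{p:prop} applies with every $d>0$. After discarding a null set
of $G$, we may assume that \eqref{eq:minvel} and \eqref{eq:graf} hold in the fiber of $G$ for
all these choices. In this fiber, the test vectors and the eigenvectors of $H_G$ together
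form a total set.

Write $J(t)=e^{itH_G}J(x/t)e^{-itH_G}$, and let $J\in\Cc_c^\infty(X;\R)$.

\smallskip
\emph{Weak limits.} We repeat the construction of Subsection~\ref{s:graf} with
$F_a=f_a+\rho_a$ for all $a$, and we call $\tilde q_a(G,y)$ the resulting partition of unity.
The proof of Lemma~\ref{l:geom} applies to it. Let
\[
\Psi=\sum_a\tilde q_aP_ay,\qquad J_r=J\circ\Psi .
\]
Then $|\Psi-y|\leq C\sqrt r$. So $J_r$ has compact support in $y$ and tends uniformly to $J$
as $r\to0$. This and the bounds below are locally uniform in $G$. We have
\[
\Lc\Psi=\sum_a\tilde q_aG_a\xi_a+\sum_{a,b}M_{ab}(F)\,(P_ay\cdot\xi_a)\,P_by .
\]
Hence $\nabla J_r\cdot G\xi=\sum_ac_a\cdot\xi_a$, where $c_a$ is smooth and compactly supported
in $Y_a(0)$. Choose $j_a$ in our countable set, equal to $1$ near $\supp c_a$, and put
\[
N_t(\phi)^2=\sum_a\big\||\gamma_a|^{1/2}j_a(x/t)\phi_t\big\|^2+\|\phi\|^2/t .
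\]
The Heisenberg derivative of $J_r(x/t)$ is $t^{-1}\mathrm{Re}\sum_ac_a(x/t)\cdot\gamma_a$.
Multiplication by $c_a(x/t)$ is bounded for the form $|\gamma_a|+1/t$, uniformly in $t$. Indeed,
after \eqref{eq:lens} this form is $t^{-1}$ times the square of a fixed Sobolev norm of order
$1/2$ in $y_a$. Consequently,
\begin{equation}\label{eq:dJ}
\Big|\frac d{dt}\langle\phi,J_r(t)\psi\rangle\Big|\leq\frac CtN_t(\phi)N_t(\psi).
\end{equation}
If $\phi$ and $\psi$ are test vectors, the right-hand side is integrable. If $\phi$ is an
eigenvector, then $J(t)\phi\to J(0)\phi$. By density, and letting $r\to0$, we conclude that
$J(t)$ has a weak limit $J^+$. This extends to every continuous $J$ vanishing at infinity.

\smallskip
\emph{Strong limits.} Fix a chart and a test vector $\psi$. By \eqref{eq:dJ},
\eqref{eq:graf}, \eqref{eq:restart} and the Cauchy--Schwarz inequality,
\[
\int_\Oc\big|\big\langle\psi^{s_k}(G),(J_r^+-J_r(s_k))\psi(G)\big\rangle\big|\,dG
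\longrightarrow0 .
\]
In each fiber, $\psi^s=J(s)\psi+O(1/s)$. So the scalar product converges for almost every $G$,
and by Fatou's lemma its limit vanishes almost everywhere. This means that
\[
\langle J^+\psi,J_r^+\psi\rangle=\langle\psi,(JJ_r)^+\psi\rangle .
\]
Letting $r\to0$ along a sequence, we get
\[
\|J^+\psi\|^2=\langle\psi,(J^2)^+\psi\rangle=\lim_{t\to\infty}\|J(t)\psi\|^2 .
\]
Thus $J(t)\psi$ converges in norm. We take $J$ in a countable dense set. It follows that, for
almost every $G$, all the limits $J^+$ are strong.

The map $J\mapsto J^+$ is then a $*$-morphism. It is nondegenerate, because
$\|x\phi_t\|=O(t)$ for a dense set of $\phi$. So $J^+=J(P^+)$ for a unique $P^+$. We have seen
that eigenvectors belong to the range of $\ind_{\{0\}}(P^+)$. By \eqref{eq:minvel}, test vectors
belong to its kernel. Together they form a total set, and this proves the last assertion. \qed

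\appendix

\section{Semiclassical calculus in the variable $G$.}\label{calculus}

We collect standard facts; see \cite[Chapters 4 and 13]{z}. All symbols in the paper are
polynomials in $\xi$. Their coefficients $c(t;y,G,\Lambda)$ satisfy
\[
|\partial_{y,G,\Lambda}^\beta c|\leq C_\beta\,t^{2\delta(1+|\beta|)} .
\]
This follows from \eqref{eq:ell} and from the definitions of $\chi$ and $\sigma_a$. For such a
$c$, the operator $\Op(c)$ acts in the variable $G$ for each fixed $y$. In particular, it
commutes with all functions of $y$. The wave packet transform is
\[
Tu(y,G,\Lambda)=C_t\int_\Mc e^{it\,\mathrm{tr}\,\Lambda(G-G')-t\,\mathrm{tr}(G-G')^2/2}\,
u(G',y)\,dG',
\]
where $C_t$ makes it isometric. Since $1-8\delta>1/2$, we have in operator norm
\begin{equation}\label{eq:A1}
\begin{gathered}
\Op(c)=T^*cT+O(t^{-1/2}),\qquad \Op(c)\Op(c')=\Op(cc')+O(t^{-1/2}),\\
[\hx,\Op(c)]=-it^{-1}\Op(\nabla_yc)=O(t^{-1/2}).
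\end{gathered}
\end{equation}
By the last formula, the factors $\hx$ may be reordered at the cost of an error
$O(t^{-1/2})$. Hence, for any representation
$b=\sum_{|\alpha|,|\beta|\leq2}c_{\alpha\beta}\,\xi^{\alpha+\beta}$,
\begin{equation}\label{eq:A2}
\langle u,\Op(b)u\rangle=\sum_{\alpha,\beta}\int c_{\alpha\beta}\,
\overline{\hx^\alpha Tu}\;\hx^\beta Tu+O(t^{-1/2})\|u\|_2^2 .
\end{equation}

The symbol $k=\xi\cdot G\xi/2$ of $K$ is a cubic polynomial, so the Moyal expansion of a
commutator with $K$ terminates. For $b$ of degree at most $2$ in $\xi$, this gives
\begin{equation}\label{eq:A3}
\begin{gathered}
t\big(\partial_t+i[K,\cdot\,]\big)\Op(b)=\Op(\Lc b)+t^{-2}\Op(b'),\\
\Lc=t\partial_t+G\xi\cdot\nabla_y-\xi\cdot\nabla_\xi-(\Lambda+\nabla_Gk)\cdot\nabla_\Lambda .
\end{gathered}
\end{equation}
Here $b'$ is a linear combination of the derivatives $\partial_y^2\partial_\Lambda b$. By
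density, \eqref{eq:A3} holds as an identity of forms on vectors with compact support in $G$
and finite norm $\|\cdot\|_2$.

Finally, \eqref{eq:lens} turns $H$ into $K+\Op(y\cdot\xi)+|y|_G^2/2+V(ty)$. The last term
commutes with $\Op(c)$. Therefore
\begin{equation}\label{eq:A4}
\big\|\zeta_1[H,\Op(c)]\zeta_1u\big\|\leq O(t^{-1/2})\,\|\langle y\rangle^2u\|_2 .
\end{equation}
This commutator is a differential operator in $y$. If $c$ is supported in a fixed ball in
$y$, we may thus replace $\|\langle y\rangle^2u\|_2$ by $\|(H+i)u\|$.

\section{A priori bounds.}\label{apriori}

We prove Lemma~\ref{l:apriori}. Let $D_a=i\partial_a$, and let $Y$ denote any of the operators
$\pm x_j$ and $D_a$. Write $\phi=\psi^s$. The bounds of Steps 1 and 2 also hold for $H\phi$,
with the same proofs and the same $L_1$: one replaces $\tau(E)$ by $E\tau(E)$ and $\psi$ by
$H\psi$ where appropriate.

\smallskip
\emph{Step 1: moments.} The operators $[H,x]=-iGp$ and $\partial_aH=|p_a|^2/2$ are
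$H$-bounded, and so are the further commutators with the $Y$. Let $\theta\in\Cc_c^\infty(\R)$.
By the Helffer--Sj\"ostrand formula, all iterated commutators of $\zeta_1\theta(H)$ with the
$Y$ are bounded from $\Hr$ to $L^2(\Mc;\Sob)$. As in \cite{gj}, we replace $H$ by a bounded
local version, $\widetilde H=\zeta_1H\tau_1(H)$. It generates the same evolution of $\psi$ and
$\phi$. The number $L_0=\max_Y\|[\widetilde H,Y]\|$ is bounded in terms of the data, and we
replace it by such a bound. Duhamel's formula gives
\[
\|\langle x\rangle^k\psi_t\|_{\Sob}=O(t^k),\qquad\|D_a\psi_t\|=O(t).
\]
We have $\phi_s=J(x/s)\psi_s+g_s$, where $g_s=[\zeta_1\tau(H),J(x/s)]\psi_s$. Writing $J$ as
a Fourier integral if $J\neq1$, we find
\begin{equation}\label{eq:gs}
\|\langle x\rangle^kg_s\|_{\Sob}=O(s^{k-1}),\qquad\|D_ag_s\|=O(1).
\end{equation}
This proves the last assertion of the lemma. It also gives
$\|\langle x\rangle^k\phi_t\|_{\Sob}=O(t^k)$ for $t\geq s$. Hence
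\begin{equation}\label{eq:mom}
\|\langle y\rangle^kw_t\|_2=O(1)\quad\text{for every }k .
\end{equation}

\smallskip
\emph{Step 2: tails.} Let $F$ be nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on
$[2,\infty)$, with $\sqrt{F'}$ smooth. Fix $t$ and set $Z(t')=(Y-L_0t')/t$. By the commutator
expansion (cf. \cite[Appendix B]{gj}), the Heisenberg derivative of $F(Z(t'))$ with respect
to $t'$ is
\[
t^{-1}\sqrt{F'}(Z)\big(i[\widetilde H,Y]-L_0\big)\sqrt{F'}(Z)+O(t^{-2})\leq O(t^{-2}).
\]
For $\psi$, the expectation of $F(Z(t'))$ is $O(t^{-2})$ at $t'=0$, hence $O(1/t)$ for
$t'\leq t$. The operator $J(x/s)$ commutes with $Y$, and $\|Yg_s\|=O(1)$. So the expectation
for $\phi$ is $O(1/t)$ at $t'=s$, and thus also at $t'=t$. We conclude that
\[
\|\ind_{Y\geq(L_0+2)t}\,\phi_t\|=O(t^{-1/2}).
\]

Let $L_1=\sqrt n\,(L_0+2)+1$. Then $\|\ind_{|y|\geq L_1}w_t\|=O(t^{-1/2})$. Next, we have
$\partial_a|y|_G^2=-|\pi_aG^{-1}y|^2\leq0$, so the phase in \eqref{eq:lens} can only lower the
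frequency $D_a$. Precisely, non-stationary phase in the direction $\pi_a$ gives, uniformly for
$|y|\leq L_1$,
\[
\ind_{D_a\geq L_1t}\;\zeta_1e^{-it|y|_G^2/2}\;\ind_{D_a\leq(L_1-1)t}=O(t^{-\infty}).
\]
Hence $\|\ind_{D_a\geq L_1t}\,w_t\|=O(t^{-1/2})$.

For the lower tail, we work in the moving frame. Let $\theta(z)=F(-16\,t^{\delta-1}z)$. Since
$K$ is linear in $G$ and $V$ does not depend on $G$, \eqref{eq:w} gives the exact identity
\[
\frac d{dt'}\langle w_{t'},\theta(D_a)w_{t'}\rangle
=\frac12\big\langle w_{t'},\theta'(D_a)|\hx_a|^2w_{t'}\big\rangle\leq0 .
\]
For $w^1$, this expectation is $O(t^{2\delta-2})$ at $t'=1$, hence at all later times. The
function $J(y)$ commutes with $D_a$, and \eqref{eq:gs} shows that
$\|D_a(w_s-Jw_s^1)\|=O(1)$. So the same bound holds for $w$ at $t'=s$, and then at $t'=t$.
Thus
\[
\|\ind_{D_a\leq-t^{1-\delta}/8}\,w_t\|=O(t^{-1/2}).
\]

\smallskip
\emph{Step 3: tails of the derivatives.} Let $L=2L_1$. Choose a coefficient
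$\Theta(t;y,\Lambda)\in[0,1]$ that vanishes on
\[
\{|y|\leq L_1,\ -t^{-\delta}/8\leq\lambda_a\leq L_1\text{ for all }a\}
\]
and equals $1$ outside
$\{|y|\leq L,\ -t^{-\delta}/4\leq\lambda_a\leq L\text{ for all }a\}$. The operator
$\Op(\Theta)$ is a function of the commuting operators $y$ and $D_a$. Let
$u=\zeta_1\Op(\Theta)w_t$. By Step 2 for $\phi$ and $H\phi$, together with \eqref{eq:A4} and
\eqref{eq:mom}, we have $\|(H+i)u\|=O(t^{-1/2})$. Hence, for $|\alpha|\leq2$,
\[
\|(\hx+G^{-1}y)^\alpha u\|=O(t^{-1/2}).
\]
With an additional weight $\langle y\rangle^4$, these norms are $O(1)$ by \eqref{eq:mom}. With
the weight $\langle y\rangle^2$ they are therefore $O(t^{-1/4})$, which gives
$\|u\|_2=O(t^{-1/4})$. Since $\zeta_1w_t=w_t$, \eqref{eq:A1} now implies
\[
\int\big(\Theta^2+1-\zeta_1\big)|\hx^\alpha v|^2=O(t^{-1/2}),\qquad|\alpha|\leq2 .
\]
The weight in this integral is nonnegative, and it is at least $1$ outside $\Gamma_t$. \qed

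\end{document}
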